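\documentclass[oneside,reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem*{q}{Question}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{step}{Step}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[H\"older conjugacy and exponential mixing]{H\"older conjugacy to an Anosov diffeomorphism implies exponential mixing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that a $C^\infty$ diffeomorphism H\"older conjugate to a transitive Anosov diffeomorphism has a unique SRB measure, which attracts Lebesgue almost every point and is exponentially mixing. The dimension and the H\"older exponents are arbitrary. This follows from a criterion that makes no reference to the derivative: a $C^\infty$ attractor with exponential shrinking has finitely many ergodic SRB measures, their basins have full volume, and each is exponentially mixing up to a period.
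\end{abstract}
\maketitle

\section{Introduction}

Let $g$ be an Anosov diffeomorphism of a closed connected Riemannian manifold $M$ of dimension $d$, and let $f$ be a diffeomorphism such that
$$
h\circ f=g\circ h
$$
for a homeomorphism $h$. We call $f$ and $g$ H\"older conjugate if both $h$ and $h^{-1}$ are H\"older continuous. Katok asked whether such an $f$ has to be Anosov. Fisher~\cite{F} proved that it does when $f$ is $C^{1+Lip}$ and the product of the two exponents exceeds $1/2$. Gogolev~\cite{G} showed that in general it does not, because stable and unstable manifolds of $f$ may be tangent.

Thus the hyperbolic splitting is lost, and one wants to know how much of the theory survives. Markov partitions and equilibrium states of H\"older potentials are carried over by $h$. The theorems of Anosov and of Sinai, Ruelle and Bowen are not. They concern the volume $m$, whereas $h$ is usually singular, and their proofs rest on the splitting.

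\begin{q}
Does a smooth diffeomorphism that is H\"older conjugate to an Anosov diffeomorphism have the statistical properties of an Anosov diffeomorphism with respect to volume?
\end{q}

Two kinds of examples at the boundary of Anosov systems bear on this. In the first, a fixed point becomes neutral. The conjugacy is then only topological, and there may be no SRB measure~\cite{HY}. In the second, one creates a tangency along a heteroclinic orbit, as in~\cite{G}. For certain surface diffeomorphisms with one cubic tangency an SRB measure was constructed by Enrich~\cite{E} and by Catsigeras and Enrich~\cite{CE}. A H\"older conjugacy by itself, however, tells us nothing about the location or the recurrence of tangencies, and it provides no cone field.

We show that the answer is nevertheless positive. Write $\E_n(x)=\frac1n\sum_{j=0}^{n-1}\delta_{f^jx}$. The \emph{basin} of a measure $\mu$ is the set of $x$ with $\E_n(x)\to\mu$. We say that $\mu$ is \emph{exponentially mixing} if for each $\beta\in(0,1]$ there are $C,\kappa>0$ such that
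$$
\Big|\int\varphi\cdot(\psi\circ f^n)\,d\mu-\int\varphi\,d\mu\int\psi\,d\mu\Big|\le Ce^{-\kappa n}\|\varphi\|_{C^\beta}\|\psi\|_{C^\beta},\qquad n\ge0 .
$$

\begin{theorem}\label{main}
Let $f$ be a $C^\infty$ diffeomorphism that is H\"older conjugate to a transitive Anosov diffeomorphism. Then $f$ has a unique SRB measure $\mu$, and the basin of $\mu$ has full volume. The measure $\mu$ is Bernoulli and exponentially mixing, and H\"older observables satisfy the almost sure invariance principle. In particular, if $f$ preserves a smooth volume, then this volume is ergodic and exponentially mixing.
\end{theorem}

The conjugacy is used mainly through a metric property, which makes sense for any attractor. Let $U\subset M$ be a nonempty open set with $f(\overline U)\subset U$; the case $U=M$ is allowed. A \emph{$k$-ball} is a continuous map $\phi$ from the closed unit ball of $\R^k$ to $M$. Its \emph{width} is
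$$
\min_{|z|=1}\dist(\phi(z),\phi(-z)).
$$
Given $\delta>0$, we say that $\phi$ is \emph{confined} on an interval $I$ if, for every integer $j\in I$, the image of $f^j\circ\phi$ lies in $U$ and has diameter at most $\delta$.

\begin{definition}
The diffeomorphism $f$ has \emph{exponential shrinking} on $U$ if there are $C,c,\delta>0$ and an integer $1\le u\le d-1$ such that, for every $n\ge0$, the following balls have width at most $Ce^{-cn}$:
\begin{enumerate}
\item[(S1)] all $(d-u+1)$-balls confined on $[0,n]$;
\item[(S2)] all $(u+1)$-balls confined on $[-n,0]$;
\item[(S3)] all $1$-balls confined on $[-n,n]$.
\end{enumerate}
\end{definition}

This property is invariant under H\"older conjugacy. It is modeled on the exponential shrinking of components in one-dimensional dynamics, which is one form of the topological Collet--Eckmann condition~\cite{PRS} and is known there to give exponential mixing~\cite{RS}. Condition (S3) is Kato's continuum-wise expansivity~\cite{Ka} with a rate.

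We say that $\mu$ has a property \emph{up to a period} if $\mu=\frac1p\sum_{j=0}^{p-1}f^j_*\mu'$, where $\mu'$ is $f^p$-invariant and $(f^p,\mu')$ has the property.

\begin{theorem}\label{attractor}
Let $f$ be a $C^\infty$ diffeomorphism with exponential shrinking on $U$.
\begin{enumerate}
\item There are finitely many ergodic SRB measures $\mu_1,\dots,\mu_l$ on $U$. They are hyperbolic, and their basins cover $m$-almost all of $U$.
\item Each $\mu_i$ is Bernoulli and exponentially mixing up to a period.
\item For every neighborhood $\cO$ of the convex hull of $\mu_1,\dots,\mu_l$, the volume of $\{x\in U:\E_n(x)\notin\cO\}$ decays exponentially.
\end{enumerate}
\end{theorem}

For conservative maps the condition on curves is enough.

\begin{theorem}\label{conservative}
Let $f$ be a $C^\infty$ diffeomorphism that preserves $m$ and satisfies \textup{(S3)} with $U=M$. Then $m$ has finitely many ergodic components. Each is hyperbolic, and is Bernoulli and exponentially mixing up to a period.
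\end{theorem}

\begin{remark}
The proofs use infinite smoothness, so they do not apply to the $C^{1+Lip}$ example of~\cite{G}. The definition of exponential shrinking does not ask for expansivity or a local product structure, but we have not verified it for attractors with folds, such as those of H\'enon.
\end{remark}

The general criteria known to us that work without a dominated splitting start from information about the derivative. Young's theorem~\cite{Yo} requires a tower with exponential tails. Existence of SRB measures follows from effective hyperbolicity~\cite{CDP}, on surfaces from a positive exponent on a set of positive area~\cite{B2}, and in any dimension from positivity of the strong exponents of Ben Ovadia and Burguet~\cite{BB}. These three results give no rate of mixing, and in high dimension ordinary nonzero exponents do not even give existence~\cite{N}. Buzzi, Crovisier and Sarig~\cite{BCS} reduced exponential mixing to strong positive recurrence and established it for measures of maximal entropy on surfaces. See~\cite{BLT} for such measures in higher dimension, and~\cite{COSY} for SRB measures of diffeomorphisms that expand on average.

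Our task is to pass from distances to derivatives, with an exponential bound on the exceptional set. After that we can apply~\cite{BCS} and~\cite{BB}. Like~\cite{B2,BB}, we use a tree of Yomdin reparametrizations and select good times along its branches. We weight the branches using Yomdin's quantitative Sard theorem. This shows that, outside a set of exponentially small volume, the charts are almost as large \emph{in every direction} as the linearized dynamics allows (Lemma~\ref{linearization}). A tangent vector that grows and then decays along a typical orbit would therefore produce a confined curve, and (S3) limits the width of that curve.

In Section 2 we relate exponential shrinking to H\"older conjugacy and to Lyapunov exponents. Section 3 collects the results that we quote. The three theorems are proved in Section 4. In the last section a variant of Gogolev's construction shows that Theorem~\ref{main} does apply to maps that are not Anosov.

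\section{Exponential shrinking versus hyperbolicity}

\begin{prop}\label{holder}
A diffeomorphism that is H\"older conjugate to an Anosov diffeomorphism $g$ has exponential shrinking on $M$.
\end{prop}

\begin{proof}
The conjugacy is uniformly continuous, so it takes confined balls to confined balls after a change of $\delta$. Its inverse is H\"older, so an exponential bound on widths for $g$ gives one for $f$. It remains to treat $g$ itself. Let $u$ be its unstable dimension.

Two points whose $g$-orbits are $\delta$-close on $[-n,n]$ are exponentially close, which is (S3). Let $\phi$ be a $(d-u+1)$-ball confined on $[0,n]$. Project it along local unstable manifolds to the local stable manifold of $\phi(0)$, a disc of dimension $d-u$. By the Borsuk--Ulam theorem there is a unit vector $z$ such that $\phi(z)$ and $\phi(-z)$ lie on one local unstable manifold. They remain $\delta$-close for $n$ iterates, so they are exponentially close. This gives (S1), and (S2) is symmetric.
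\end{proof}

\begin{prop}\label{exponents}
Let $f$ be $C^2$ and let $\nu$ be an ergodic measure on $U$. If \textup{(S3)} holds, then $\nu$ has no Lyapunov exponent in $(-c,c)$. If \textup{(S1)} and \textup{(S2)} hold too, then $\nu$ has exactly $u$ positive exponents.
\end{prop}

\begin{proof}
The support of $\nu$ is a compact subset of $U$. Let $\lambda$ be an exponent and let $\varepsilon>0$. Use Lyapunov charts along a typical orbit $f^jx$, with radii at least a constant times $e^{-\varepsilon|j|}$ and distortion at most a constant times $e^{\varepsilon|j|}$~\cite[Supplement]{KH}. After a cutoff, the maps representing $f$ become $C^1$-small perturbations of linear maps of $\R^d$.

The Hadamard--Perron theorem~\cite[Theorem 6.2.8]{KH} gives two invariant families of graphs with small Lipschitz constants, one over the Oseledets spaces with exponents $\le\lambda$ and one over those with exponents $\ge\lambda$. Their intersection is a graph over the space with exponent $\lambda$. On it the $j$-th iterate increases the distance to the origin by a factor of at most $e^{(|\lambda|+\varepsilon)|j|}$. For large $n$, this graph therefore contains a path of width at least $e^{-(|\lambda|+4\varepsilon)n}$ that is unaffected by the cutoff and confined on $[-n,n]$. By (S3), $|\lambda|+4\varepsilon\ge c$.

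If $\nu$ had more than $d-u$ negative exponents, a local stable manifold would contain a $(d-u+1)$-ball of positive width confined on $[0,\infty)$, contrary to (S1). In the same way (S2) excludes more than $u$ positive exponents.
\end{proof}

Proposition~\ref{exponents} says nothing about Lebesgue typical orbits. Such an orbit might pass very close to tangencies and lose most of its expansion there. Ruling this out is the main work below.

\section{Reparametrizations, horseshoes and strong positive recurrence}

From now on $f$ is $C^\infty$. We write $s_1(A)\ge\dots\ge s_d(A)$ for the singular values of a linear map $A$. Let $Q=[0,1]^d$ and, for a $C^r$ map $\Phi$ on $Q$, put $\|\Phi\|_{C^r}=\max_{1\le j\le r}\sup\|D^j\Phi\|$. A \emph{box} in $\R^{d'}$ is an integer translate of $[0,1)^{d'}$.

\begin{theorem}[\cite{Y1}, \cite{Y2}, \cite{Gr}]\label{yomdin}
For $r\ge2$ and $d'\ge d$ there is $C_r=C(r,d,d')\ge1$ with the following properties. Let $R\ge1$ and let $\Phi\colon Q\to\R^{d'}$ satisfy $\|\Phi\|_{C^r}\le R$.
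\begin{enumerate}
\item[(Y1)] The preimage of each box is covered by the images of at most $C_rR^{d/r}$ maps $\psi\colon Q\to Q$ with $\|\psi\|_{C^r}\le1$ and $\|\Phi\circ\psi\|_{C^r}\le1$.
\item[(Y2)] If $\lambda_1\ge\dots\ge\lambda_d\ge1$, then the image under $\Phi$ of
$$
\{y\in Q: s_i(D\Phi(y))\le\lambda_i\text{ for all }i\}
$$
meets at most $C_rR^{d/r}\lambda_1\cdots\lambda_d$ boxes.
\end{enumerate}
\end{theorem}

Here (Y1) is the Yomdin--Gromov reparametrization lemma. Statement (Y2) is the quantitative Sard theorem at scale one~\cite[Theorem 1.1]{Y1}, \cite[Theorem 9.2]{YC}.

For an invariant measure $\mu$, let $\lambda^+(\mu)$ and $\lambda^-(\mu)$ be the integrals of the sums of the positive and of the negative exponents. Put
$$
P(\mu)=h_\mu(f)-\lambda^+(\mu).
$$
By Ruelle's inequality $P\le0$. A measure with a positive exponent almost everywhere is SRB if and only if $P(\mu)=0$, and then almost all its ergodic components are SRB~\cite{LY}. Let $B_n(z,\rho)$ denote the Bowen ball of length $n$ and radius $\rho$.

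\begin{theorem}[{\cite[Theorem 3.1]{PS}}]\label{counting}
Let $\mu$ be invariant and let $\rho,\gamma>0$. There is a neighborhood $\cO$ of $\mu$ such that, for large $n$, the set $\{x:\E_n(x)\in\cO\}$ is covered by $e^{(h_\mu(f)+\gamma)n}$ balls $B_n(z,\rho)$.
\end{theorem}

\begin{theorem}[{\cite{K}, \cite[Theorem 3.3]{ACW}, \cite[Proposition 4.8]{Bo}}]\label{horseshoes}
Let $\nu$ be an ergodic hyperbolic measure with positive entropy. There are transitive locally maximal hyperbolic sets $H_i$ converging to the support of $\nu$ such that $\liminf h_{\rm top}(f|H_i)\ge h_\nu(f)$, and such that the invariant measures on $H_i$ and their Lyapunov exponents converge uniformly to $\nu$ and its exponents.

For any transitive locally maximal hyperbolic set $H$ and any neighborhood $V$ of $H$,
$$
\liminf_{n\to\infty}\frac1n\log m\Big(\bigcap_{j=0}^nf^{-j}V\Big)\ge\max_{\nu'(H)=1}P(\nu').
$$
\end{theorem}

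The \emph{Pesin block} $\Lambda(\chi,\varepsilon,K)$ is the compact set of points $x$ whose orbit carries an invariant splitting $E^u\oplus E^s$ with
$$
\|Df^{k}|E^s(f^nx)\|,\ \|Df^{-k}|E^u(f^nx)\|\le Ke^{-\chi k+\varepsilon|n|},\qquad n\in\mathbb Z,\ k\ge0 .
$$
Ergodic hyperbolic measures fall into homoclinic classes~\cite[Section 2]{BCS}. For small $\varepsilon$ the local invariant manifolds have uniform size and vary continuously on a block. Hence we have the following standard fact.
\begin{enumerate}
\item[(H)] There is $\rho_0>0$, depending on the block, such that two ergodic measures that charge the intersection of the block with one ball of radius $\rho_0$ belong to the same class.
\end{enumerate}

The next statement is~\cite[Theorem G]{BCS} for the geometric potential.

\begin{theorem}[\cite{BCS}]\label{spr}
Let $\mu$ be an ergodic hyperbolic SRB measure. Suppose there is $\chi>0$ such that for every $\varepsilon>0$ there are $K,\kappa,\tau>0$ with
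$$
P(\nu)>-\kappa\quad\Longrightarrow\quad\nu(\Lambda(\chi,\varepsilon,K))>\tau
$$
for all ergodic $\nu$ in the class of $\mu$. Then $\mu$ is the only SRB measure in its class, it is Bernoulli up to a period, and H\"older observables satisfy the almost sure invariance principle. If $\mu$ is mixing, then it is exponentially mixing.
\end{theorem}

The last result is a special case of the strong Viana conjecture proved in~\cite[Section 1.2]{BB}. We need it only for the statement about basins in Theorem~\ref{attractor}, and only when $l>1$.

\begin{theorem}[\cite{BB}]\label{viana}
Let $1\le u\le d-1$ and $\chi>0$. Almost every $x$ with the following two properties lies in the basin of an ergodic SRB measure.
\begin{enumerate}
\item[(V1)] $\displaystyle\lim_{p\to\infty}\limsup_{n\to\infty}\frac1n\Big(\log\|\wedge^uDf^n_x\|-\frac1p\sum_{j<n}\log\max_{0\le i<u}\|\wedge^iDf^p_{f^jx}\|\Big)>\chi$.
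\item[(V2)] The upper density of $\{j\ge0:s_{u+1}(Df^p_{f^jx})\ge e^{-\chi p}\}$ tends to $0$ as $p\to\infty$.
\end{enumerate}
\end{theorem}

\section{SRB measures exist and mix exponentially}

Put $W=f(\overline U)$. This is a compact subset of $U$, and its interior contains the support of every invariant measure on $U$. The proof has three steps.

\begin{step}
Assume \textup{(S3)}. For every $\eta\in(0,1)$ there are $K,\kappa>0$ with the following property. For large $n$ and every $x\in W$ outside an exceptional set of volume at most $e^{-\kappa n}$, there is a set $G\subset[\sqrt n,n]$ of at least $(1-\eta)n$ integers such that
\begin{equation}\label{times}
|Df^{t-j}v|\le Ke^{-cj/3}\max\big(|Df^tv|,\,e^{ct/4}|v|\big)
\end{equation}
for all $t\in G$, $0\le j\le t/3$ and $v\in T_xM$. If \textup{(S1)} holds too, then
\begin{equation}\label{growth}
s_u(Df^t_x)\ge e^{ct/3},\qquad t\in G.
\end{equation}
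\end{step}

\begin{step}
Assume \textup{(S1)--(S3)}. Every probability measure $\mu$ on $W$ that is not an SRB measure has a neighborhood $\cO$ such that $m\{x\in W:\E_n(x)\in\cO\}$ decays exponentially.
\end{step}

\begin{step}
Assume the hypotheses of Theorem~\ref{attractor} or of Theorem~\ref{conservative}. For every $\varepsilon>0$ there are $K,\kappa>0$ such that every ergodic measure $\nu$ on $U$ with $P(\nu)>-\kappa$ satisfies $\nu(\Lambda(c/2,\varepsilon,K))\ge9/10$.
\end{step}

We begin with a construction that uses none of the conditions (S1)--(S3).

\medskip
{\bfseries A weighted tree of charts.}
Embed $M$ isometrically in $\R^{d'}$ and extend $f$ to a smooth compactly supported map of $\R^{d'}$. Let $L\ge e$ bound the derivative of this extension and the derivative of $f^{-1}$ on $M$. Given $\theta>0$, choose $r\ge2$ with $L^{2d/r}<e^{\theta^2}$. Then choose $N$ so large that $R=2L^N$ and $T=(2+\log R)^d$ satisfy
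\begin{equation}\label{choice}
3^{d'}(2e)^d\,T\,C_r^2R^{2d/r}\le e^{\theta^2N}.
\end{equation}
Put $F=f^N$. If $\|\sigma\|_{C^r}\le\rho$, the chain rule gives $\|F\circ\sigma\|_{C^r}\le L^N\rho+O(\rho^2)$. So we can fix $\rho>0$ such that
\begin{equation}\label{rho}
\rho\sqrt d\,L^N\le\delta,\qquad\text{and}\qquad\|\sigma\|_{C^r}\le\rho\ \Longrightarrow\ \|F\circ\sigma\|_{C^r}\le\rho R .
\end{equation}
Cover $W$ by the images of finitely many smooth embeddings $\sigma\colon Q\to U$ with $\|\sigma\|_{C^r}\le\rho$, and fix one of them. Below, $C$ denotes constants that may depend on all these choices, but not on points, vectors or times.

We build a rooted tree whose edges carry a map $\psi\colon Q\to Q$ and a weight $J\ge1$. A vertex at depth $j$ corresponds to the composition $\Psi_j=\psi_1\circ\dots\circ\psi_j$ along its branch, and will satisfy
\begin{equation}\label{bounded}
\|F^j\circ\sigma\circ\Psi_j\|_{C^r}\le\rho .
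\end{equation}
The root is $\Psi_0=\mathrm{id}$. Given a vertex $\Psi_{j-1}$, put $\Phi=\rho^{-1}F^j\circ\sigma\circ\Psi_{j-1}$, so that $\|\Phi\|_{C^r}\le R$. The \emph{type} of $y\in Q$ is $(\lambda_1,\dots,\lambda_d)$, where $\lambda_i$ is the least of the numbers $1,e,e^2,\dots$ that is at least $s_i(D\Phi(y))$. There are at most $T$ types.

For each type, and each box that meets the $\Phi$-image of the points of that type, attach to the vertex one edge for every map $\psi$ that (Y1) provides for the box. Give these edges the weight $J=\lambda_1\cdots\lambda_d$. The new vertices satisfy~\eqref{bounded}. By (Y1) and (Y2), the sum of $1/J$ over the edges leaving a vertex is at most $TC_r^2R^{2d/r}$. Hence, by~\eqref{choice},
\begin{equation}\label{kraft}
\sum_{\text{vertices at depth }n}\frac{(2e)^{dn}}{J_1\cdots J_n}\le e^{\theta^2Nn}.
\end{equation}

To each $y_0\in Q$ we assign a branch and points $y_j\in Q$ with $\Psi_j(y_j)=y_0$. Given $\Psi_{j-1}$ and $y_{j-1}$, consider the edges attached to the type of $y_{j-1}$ and to the box containing $\Phi(y_{j-1})$. Choose among them an edge $\psi_j$, and a point $y_j$, with $\psi_j(y_j)=y_{j-1}$. Define the \emph{loss} at step $j$ by
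$$
\ell_j=\log\frac{(2e)^d}{J_j\,|\det D\psi_j(y_j)|}.
$$
As long as the losses are finite we have two norms on $\R^d$,
$$
|v|_j=\rho^{-1}|D(F^j\circ\sigma)(y_0)v|,\qquad\|v\|_j=|D\Psi_j(y_j)^{-1}v| .
$$
The first measures the iterate of $v$, and the second measures $v$ in the $j$-th chart. By~\eqref{bounded}, $\|v\|_j\ge\max_{a\le j}|v|_a$. The next lemma says that the reverse inequality almost holds at most points.

\begin{lemma}\label{linearization}
We have $\ell_j\ge0$ and, when $\ell_1,\dots,\ell_j$ are finite,
\begin{equation}\label{onestep}
\|v\|_j\le e^{\ell_j}\max\big(\|v\|_{j-1},\,|v|_j\big).
\end{equation}
The points $y_0$ with $\ell_1+\dots+\ell_n\ge2\theta^2Nn$ lie in a set of measure at most $e^{-\theta^2Nn}$.
\end{lemma}

\begin{proof}
Put $A=D\Phi(y_{j-1})$ and $S=D\psi_j(y_j)$. Then $\|S\|\le1$ and $\|AS\|\le1$. Let $\Gamma$ be the symmetric operator with the eigenvectors of $A^*A$ and the eigenvalues $\max(1,s_i(A))$. Then
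$$
|\Gamma w|\le2\max(|w|,|Aw|),\qquad\det\Gamma\ge e^{-d}J_j .
$$
Consequently $\|\Gamma S\|\le2$ and $|\det\Gamma S|\ge2^de^{-\ell_j}$. This gives $\ell_j\ge0$ and $\|(\Gamma S)^{-1}\|\le e^{\ell_j}/2$. Thus
$$
|S^{-1}w|=|(\Gamma S)^{-1}\Gamma w|\le e^{\ell_j}\max(|w|,|Aw|),
$$
which is~\eqref{onestep} for $w=D\Psi_{j-1}(y_{j-1})^{-1}v$.

If $\ell_1+\dots+\ell_n\ge2\theta^2Nn$, then $y_0$ lies in the image under $\Psi_n$ of the set where
$$
|\det D\Psi_n|\le\frac{(2e)^{dn}}{J_1\cdots J_n}\,e^{-2\theta^2Nn}.
$$
The right side also bounds the measure of this image. Now sum over the vertices at depth $n$ and use~\eqref{kraft}.
\end{proof}

The tree also gives the following known consequence of Yomdin's theory; compare~\cite{B1}.

\begin{lemma}\label{volume}
For every $\gamma>0$ there are $\rho,C>0$ such that, for all $z\in M$, $n\ge1$, $1\le k\le d$ and $X>0$,
$$
m\{x\in W\cap B_n(z,\rho):\|\wedge^kDf^n_x\|\ge X\}\le Ce^{\gamma n}/X .
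$$
\end{lemma}

\begin{proof}
Take $\theta^2=\gamma$ and $b=\lfloor(n-1)/N\rfloor$. If $\sigma(y_0)\in B_n(z,\rho)$, then at each of the first $b$ steps there are at most $3^{d'}$ possible boxes. So these points use at most $(3^{d'}TC_rR^{d/r})^b\le e^{\gamma n}$ vertices at depth $b$.

Since $\|D\Psi_b\|\le1$, we have $\|\wedge^k(D\Psi_b)^{-1}\|\le|\det D\Psi_b|^{-1}$. Therefore, by~\eqref{bounded}, the inequality $\|\wedge^kDf^n_{\sigma(y_0)}\|\ge X$ forces $|\det D\Psi_b(y_b)|\le C/X$. Each vertex thus accounts for volume at most $C/X$.
\end{proof}

\begin{proof}[Proof of Step 1]
Choose $\theta$ with
$$
3\theta\le\eta,\qquad\theta\,(1+3c^{-1}\log L)\le c/4,
$$
and build the tree. Put $n'=\lfloor n/N\rfloor$. Call a point exceptional if, for one of the charts $\sigma$, it lies in the $\sigma$-image of the set that Lemma~\ref{linearization} gives at depth $n'$. For large $n$ the exceptional set has volume at most $e^{-\kappa n}$, where $\kappa=\theta^2/2$.

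Let $x=\sigma(y_0)$ be nonexceptional. Call $b\in[1,n']$ \emph{good} if
$$
\ell_a+\dots+\ell_b\le\theta N(b-a+1)\qquad\text{for all }1\le a\le b .
$$
Working from the right, we can cover the other indices by disjoint intervals, on each of which the average loss exceeds $\theta N$. The losses are nonnegative and their sum is less than $2\theta^2Nn'$. So at most $2\theta n'$ indices are not good. Let $G$ be the set of integers $t\in[\sqrt n,n]$ such that $b=\lfloor t/N\rfloor$ is good. For large $n$ it has at least $(1-\eta)n$ elements, and the corresponding indices $b$ are large. Fix one of them.

\medskip
{\bfseries The chart is small at intermediate times.}
By~\eqref{rho} and~\eqref{bounded}, the sets $f^i(\sigma\Psi_b(Q))$, $0\le i\le Nb$, have diameter at most $\delta$. They lie in $U$. Let $0\le a\le b$ and $k=\min(a,b-a)$, and consider
$$
\phi=F^a\circ\sigma\circ\Psi_b=(F^a\circ\sigma\circ\Psi_a)\circ\psi_{a+1}\circ\dots\circ\psi_b .
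$$
The restriction of $\phi$ to any segment in $Q$ is a $1$-ball confined on $[-Nk,Nk]$. By (S3), $\phi(Q)$ has diameter at most $Ce^{-cNk}$. By the chain rule, $\|D^2\phi\|\le\rho(b-a+1)$. Comparing each partial derivative with a one-sided difference quotient of step $\frac12e^{-cNk/2}$, we get $\|D\phi\|\le C(b-a+1)e^{-cNk/2}$. At the point $y_b$ this reads
\begin{equation}\label{small}
|v|_a\le C(b-a+1)\,e^{-cN\min(a,b-a)/2}\,\|v\|_b .
\end{equation}

\medskip
{\bfseries The chart is determined by the two ends.}
We claim that
\begin{equation}\label{ends}
\|v\|_b\le C\max\big(|v|_b,\,e^{cNb/4}|v|\big).
\end{equation}
Let $v\ne0$. Iterating~\eqref{onestep} and using that $b$ is good, we get either $\|v\|_b\le e^{\theta Nb}|v|$, which implies~\eqref{ends}, or
\begin{equation}\label{index}
\|v\|_b\le e^{\theta N(b-a+1)}|v|_a\qquad\text{for some }1\le a\le b .
\end{equation}
In the second case~\eqref{small} gives
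$$
1\le C(b-a+1)\exp\big(\theta N(b-a+1)-cN\min(a,b-a)/2\big).
$$
If $a\ge b/2$, then $b-a\le C$, because $\theta\le c/4$. So~\eqref{index} yields $\|v\|_b\le C|v|_b$. If $a<b/2$, then $a\le3\theta b/c$, because $b$ is large. So~\eqref{index} yields
$$
\|v\|_b\le e^{\theta Nb}L^{Na}|v|\le e^{cNb/4}|v|.
$$
This proves~\eqref{ends}.

For $b/2\le a\le b$, inequalities~\eqref{small} and~\eqref{ends} give
$$
|v|_a\le Ce^{-cN(b-a)/3}\max\big(|v|_b,\,e^{cNb/4}|v|\big).
$$
If $j\le t/3$, then $a=\lfloor(t-j)/N\rfloor$ is at least $b/2$. Fewer than $N$ additional iterates change lengths by a bounded factor, so~\eqref{times} follows.

\medskip
{\bfseries There are $u$ growing directions.}
Assume (S1) and suppose that $s_u(Df^t_x)<e^{ct/3}$. Then $|v|_b\le Ce^{cNb/3}|v|$ on a subspace $V\subset\R^d$ of dimension $d-u+1$. By~\eqref{ends} the same bound holds for $\|v\|_b$. In other words, on $V'=D\Psi_b(y_b)^{-1}V$,
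$$
|D\Psi_b(y_b)z|\ge\beta|z|,\qquad\beta=C^{-1}e^{-cNb/3}.
$$
Put $\tau=\beta/(4db)$. Choose a Euclidean ball of radius $\tau$ inside $Q$ whose center $y'$ is within $\tau\sqrt d$ of $y_b$. Since $\|D^2\Psi_b\|\le b$, on this ball $D\Psi_b$ differs from $D\Psi_b(y_b)$ by at most $\beta/2$. Hence
$$
|\Psi_b(y'+\tau z)-\Psi_b(y'-\tau z)|\ge\tau\beta
$$
for all unit vectors $z\in V'$. Therefore $z\mapsto\sigma\Psi_b(y'+\tau z)$ is a $(d-u+1)$-ball of width at least $e^{-2cNb/3}/(Cb)$. It is confined on $[0,Nb]$. For large $b$ this contradicts (S1), and~\eqref{growth} is proved.
\end{proof}

We now translate Step 1 into a statement about measures. Fix $\eta$, the corresponding $K$, and an integer $1\le u\le d-1$. In the bundle of tangent $u$-planes consider the compact set
$$
Y_K=\big\{(x,E):\|Df^{-j}|E\|\le Ke^{-cj/3}\text{ for all }j\ge0\big\}.
$$
If $(x,E)\in Y_K$ and $x$ is Oseledets regular, then $E\subset E^u(x)$. Call a pair $(x,E)$ \emph{$n$-expanding} if $x$ is nonexceptional at time $n$ and
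$$
|Df^tv|\ge e^{ct/4}|v|\qquad\text{for all }v\in E,\ t\in G .
$$
For such a pair and $t\in G$, the plane $Df^tE$ satisfies the inequalities defining $Y_K$ for all $j\le\sqrt n/3$, by~\eqref{times}. These inequalities are closed conditions. So we obtain the following.
\begin{enumerate}
\item[(L)] If $(x_i,E_i)$ is $n_i$-expanding and $n_i\to\infty$, then every limit of the empirical measures of these pairs, over $n_i$ iterates, is invariant and gives mass at least $1-\eta$ to $Y_K$.
\end{enumerate}

\begin{proof}[Proof of Step 2]
First we check that every nonexceptional $x$ belongs to an $n$-expanding pair. For $t\in G$ let $S_t\subset T_xM$ be spanned by the $d-u$ least expanded singular directions of $Df^t_x$. The $u$-planes that make an angle less than $\alpha$ with $S_t$ have measure $O(\alpha)$ in the Grassmannian. So some $u$-plane $E$ makes an angle at least $1/(Cn)$ with every $S_t$. By~\eqref{growth}, for $v\in E$ and $t\in G$,
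$$
|Df^tv|\ge\frac{e^{ct/3}}{Cn}|v|\ge e^{ct/4}|v|,
$$
since $t\ge\sqrt n$ and $n$ is large.

Suppose that $x_i$ is nonexceptional at time $n_i\to\infty$ and $\E_{n_i}(x_i)\to\mu$. Complete each $x_i$ to an expanding pair, and let $\hat\mu$ be any limit as in (L). By Proposition~\ref{exponents}, $\dim E^u=u$ almost everywhere. So $E=E^u(x)$ on a set of $\hat\mu$-measure at least $1-\eta$. The function $\log|\det(Df|E)|$ is continuous and bounded in absolute value by $d\log L$. It follows that
\begin{equation}\label{jacobian}
\liminf_{i\to\infty}\frac1{n_i}\log\|\wedge^uDf^{n_i}_{x_i}\|\ge\lambda^+(\mu)-2d\eta\log L .
\end{equation}

Now let $\mu$ be a measure that is not SRB. If it is not invariant, then a small neighborhood of $\mu$ contains no $\E_n(x)$ with $n$ large. Otherwise $P(\mu)=-4\gamma<0$. Apply Step 1 with $2d\eta\log L<\gamma$. By~\eqref{jacobian}, there is a neighborhood $\cO$ of $\mu$ such that, for large $n$, every nonexceptional $x$ with $\E_n(x)\in\cO$ satisfies
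$$
\|\wedge^uDf^n_x\|\ge e^{(\lambda^+(\mu)-\gamma)n}.
$$
Take $\rho$ from Lemma~\ref{volume} and shrink $\cO$ as in Theorem~\ref{counting}. Then
$$
m\{x\in W:\E_n(x)\in\cO\}\le e^{-\kappa n}+Ce^{(h_\mu(f)-\lambda^+(\mu)+3\gamma)n}=e^{-\kappa n}+Ce^{-\gamma n}.
$$
\end{proof}

\begin{proof}[Proof of Step 3]
Fix $\eta$ and take $K$ and $\kappa$ from Step 1. We may assume that $\kappa\le c$. Let $\nu$ be an ergodic measure on $U$ with $P(\nu)>-\kappa$. It is hyperbolic by Proposition~\ref{exponents}. Let $u$ be its unstable dimension. In the conservative case $u$ may depend on $\nu$, but $1\le u\le d-1$ because the exponents add up to zero. Since $\lambda^+(\nu)\ge c$, the entropy of $\nu$ is positive. We claim that
\begin{equation}\label{tight}
\nu\{x:(x,E^u(x))\in Y_K\}\ge1-\eta .
\end{equation}

Let $H_i$ be given by Theorem~\ref{horseshoes}. For large $i$ this set carries a measure with $P>-\kappa$, and all its unstable exponents exceed $3c/4$. Using an unstable cone field, choose a compact isolating neighborhood $V\subset W$ of $H_i$ with the following property. Each $x\in\bigcap_{j=0}^nf^{-j}V$ has a $u$-plane on which $|Df^tv|\ge C_i^{-1}e^{ct/2}|v|$ for all $t\le n$.

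For large $n$ this intersection has volume greater than $e^{-\kappa n}$. So it contains a nonexceptional point, and this point belongs to an $n$-expanding pair. Letting $n\to\infty$ and using (L), we get an invariant measure on $V$, hence on $H_i$, that gives mass at least $1-\eta$ to the projection of $Y_K$. This projection is compact, and the measures converge to $\nu$ as $i\to\infty$. This proves~\eqref{tight}.

\medskip
{\bfseries The Oseledets splittings converge.}
Suppose that Step 3 fails for some $\varepsilon$. Then there are ergodic measures $\nu_i$ with
\begin{equation}\label{contrary}
P(\nu_i)\to0,\qquad\nu_i(\Lambda(c/2,\varepsilon,i))<9/10 .
\end{equation}
We may assume that they have the same unstable dimension $u$. We may also assume that their lifts by $x\mapsto(x,E^u(x),E^s(x))$ converge to a measure $\hat\mu$ on triples $(x,E,E')$. Let $\mu$ be its projection to $M$. We show that
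\begin{equation}\label{splitting}
E=E^u(x),\qquad E'=E^s(x)\qquad\hat\mu\text{-almost everywhere.}
\end{equation}
For each $\eta$, inequality~\eqref{tight} applies to $\nu_i$ when $i$ is large. Hence $E\subset E^u(x)$ almost everywhere.

In the conservative case $f^{-1}$ satisfies the same hypothesis and has the same function $P$. So also $E'\subset E^s(x)$, and~\eqref{splitting} follows by counting dimensions.

In the case of Theorem~\ref{attractor}, Proposition~\ref{exponents} gives $E=E^u(x)$. Hence $\lambda^+(\nu_i)\to\lambda^+(\mu)$. The sum $\lambda^++\lambda^-$ is the integral of $\log|\det Df|$, so
$$
\int\log|\det(Df|E')|\,d\hat\mu=\lim\lambda^-(\nu_i)=\lambda^-(\mu).
$$
By the ergodic theorem the left side is the mean forward growth rate of volume in $E'$. At an Oseledets regular point this rate is a sum of $d-u$ of the exponents. It exceeds the sum of the negative exponents unless $E'=E^s(x)$. This proves~\eqref{splitting}.

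\medskip
{\bfseries A common Pesin block.}
Choose $\alpha>0$ with $2\alpha(c+\log L)\le\min(\varepsilon,c/4)$. By~\eqref{splitting} and Proposition~\ref{exponents}, there is $p$ such that the open conditions
$$
\|Df^{-p}|E\|<e^{-3cp/4},\qquad\|Df^p|E'\|<e^{-3cp/4}
$$
hold on a set of $\hat\mu$-measure greater than $1-\alpha/20$. So, for large $i$, the set $B$ where one of them fails for $(E^u,E^s)$ has $\nu_i(B)<\alpha/20$.

Apply the maximal ergodic inequality to $f^p$ and to $f^{-p}$. For $x$ in a set of $\nu_i$-measure at least $9/10$ and for every integer $q\ge1$, at most $2\alpha q$ of the points $f^{jp}x$, $|j|<q$, lie in $B$. Cut the orbit segment from time $n$ to time $n\pm k$ at the multiples of $p$. We find that $\|Df^k|E^s(f^nx)\|$ and $\|Df^{-k}|E^u(f^nx)\|$ are at most
$$
L^{2p}\exp\Big(-\tfrac{3c}4(k-2p)+2\alpha(c+\log L)(|n|+k+2p)\Big)\le K'e^{-ck/2+\varepsilon|n|},
$$
where $K'$ does not depend on $i$. This contradicts~\eqref{contrary}.
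\end{proof}

\begin{proof}[Proof of Theorems~\ref{attractor} and~\ref{conservative}]
By Step 3, all ergodic SRB measures on $U$ charge a single Pesin block. By (H) they lie in finitely many homoclinic classes. Step 3 also verifies the hypothesis of Theorem~\ref{spr}. So there are finitely many such measures $\mu_1,\dots,\mu_l$, and each is Bernoulli up to a period $p$. The hypotheses on $f$ pass to $f^p$, with a smaller $\delta$. Applying Step 3 and Theorem~\ref{spr} to $f^p$, we see that the Bernoulli components are exponentially mixing.

In the conservative case the normalized volume is an SRB measure by Pesin's formula. So it is a convex combination of the $\mu_i$, and Theorem~\ref{conservative} follows.

In the case of Theorem~\ref{attractor}, the SRB measures on $U$ form the convex hull of the $\mu_i$. Step 2 and compactness show that this hull is nonempty, and they give assertion (3) for points of $W$. Since $f(U)\subset W$, it holds for points of $U$. By the Borel--Cantelli lemma, for almost every $x\in W$ all limit points of $\E_n(x)$ lie in the hull. If $l=1$, this finishes the proof.

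In general we check the hypotheses of Theorem~\ref{viana} with $\chi=c/2$. For each rational $\eta$, almost every $x\in W$ is nonexceptional at all large times. Choose a subsequence along which $\E_n(x)$ converges to a measure $\mu$. By~\eqref{jacobian}, the left side of (V1) is at least
$$
\lambda^+(\mu)-\lim_{p\to\infty}\frac1p\int\log\max_{0\le i<u}\|\wedge^iDf^p\|\,d\mu .
$$
This is the integral of the $u$-th exponent, so it is at least $c$. The upper density in (V2) is at most
$$
\max_{1\le i\le l}\mu_i\{y:s_{u+1}(Df^p_y)\ge e^{-cp/2}\},
$$
because these sets are closed. By Proposition~\ref{exponents} this tends to zero. Hence almost every point of $W$, and so of $U$, lies in the basin of some $\mu_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{holder}, Theorem~\ref{attractor} applies with $U=M$. Suppose that there are two distinct ergodic SRB measures $\mu_1$ and $\mu_2$, and put $\mu=(\mu_1+\mu_2)/2$.

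Since $M$ is connected, the transitive Anosov diffeomorphism $g$ is topologically mixing. So $f$ is expansive and has specification. By~\cite[Theorem B]{EKW} there are ergodic measures $\nu_i\to\mu$ with $h_{\nu_i}(f)\to h_\mu(f)$. The function
$$
\lambda^+(\nu)=\inf_n\frac1n\int\log\max_{0\le k\le d}\|\wedge^kDf^n\|\,d\nu
$$
is upper semicontinuous, so $P(\nu_i)\to0$. By Step 3 there is a Pesin block $\Lambda$, satisfying (H), with $\nu_i(\Lambda)\ge9/10$ for large $i$.

Along a subsequence the restrictions $\nu_i|_\Lambda$ converge to a measure $\mu'\le\mu$ on $\Lambda$ of mass at least $9/10$. Since this mass exceeds $1/2$, the support of $\mu'$ has positive measure for both $\mu_1$ and $\mu_2$. So for $k=1,2$ there is an open ball of radius $\rho_0$ whose intersection with $\Lambda$ is charged by $\mu_k$ and by $\mu'$. It is then charged by $\nu_i$ for large $i$. By (H), the measures $\mu_1$, $\nu_i$ and $\mu_2$ belong to one class. This contradicts Theorem~\ref{spr}.

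Thus $f$ has a unique SRB measure. The same argument applies to every power of $f$, so the period is one. The remaining assertions follow from Theorems~\ref{attractor} and~\ref{spr}.
\end{proof}

\section{A non-Anosov example}

We use the twist of~\cite{E} and~\cite{G}. We switch it on in the fibers of a skew product, which makes the estimates short.

\begin{prop}
There is a $C^\infty$ volume preserving diffeomorphism of $\T^4$ that satisfies the hypothesis of Theorem~\ref{main} and is not Anosov.
\end{prop}

\begin{proof}
Let $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, with unstable eigenvalue $a$. Let $(\xi,\zeta)$ be orthonormal coordinates along the unstable and stable directions, and let $(\varrho,\omega)$ be the corresponding polar coordinates at $0\in\T^2$. Choose $\gamma\colon[0,\infty)\to[0,\pi/2]$, a smooth function of $\varrho^2$ that vanishes for $\varrho\ge r_1$, such that
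$$
\gamma(0)=\pi/2,\qquad-1\le\varrho\gamma'(\varrho)\le0,\qquad1-2\gamma(\varrho)/\pi\ge\varrho^2\quad\text{for }\varrho\le1 .
$$
By rescaling, $r_1$ can be made arbitrarily small. For $t\in[0,1]$ let $\Theta_t$ rotate the circle of radius $\varrho$ clockwise by $\varphi=t\gamma(\varrho)$. Then $\Theta_t$ preserves area and $\|D\Theta_t\|\le2$. We have $2\cos\omega\sin(\omega-\varphi)\le1-\sin\varphi\le\cos\varphi$. So the $(\xi,\xi)$ entry of $D\Theta_t(z)$ satisfies
\begin{equation}\label{entry}
\cos\varphi+\varrho\varphi'\cos\omega\sin(\omega-\varphi)\ge\tfrac12\cos\varphi\ge\tfrac12\max\big(1-t,\,\dist(z,0)^2\big).
\end{equation}

Let $q\ne0$ be a point homoclinic to $0$ under $A$, and put $2c_0=\inf_{n\ne0}\dist(A^nq,q)>0$. Let $V$ be the ball of radius $r_0\le c_0$ around $q$. If $x$ and $A^{\pm k}x$ lie in $V$, where $k\ge1$, then $\dist(A^{\pm k}x,A^{\pm k}q)\ge c_0$. Hence
\begin{equation}\label{return}
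r_0\ge\dist(x,q)\ge c_0a^{-k}.
\end{equation}
Take a smooth function $\tau\colon\T^2\to[0,1]$ supported in $V$, with $\tau(q)=1$ and $1-\tau(x)\ge\dist(x,q)^2$. Define
$$
f(x,z)=\big(Ax,\,A^3\Theta_{\tau(x)}(z)\big),\qquad g=A\times A^3 .
$$
The map $f$ preserves volume. At $(q,0)$ the unstable direction of the fiber is turned into the stable one. It is therefore contracted in both the past and the future, and $f$ is not Anosov.

Consider two orbits $(x_j,z_j)$ and $(x_j',z_j')$ that are $10^{-3}$-close for $|j|\le n$. Put $\varepsilon_j=a^{|j|-n}$ and $\Delta_j=z'_j-z_j$. Then $\dist(x_j,x'_j)\le C\varepsilon_j$ and, if $r_1$ is small,
$$
\Delta_{j+1}=A^3M_j\Delta_j+O(\varepsilon_j).
$$
Here $M_j$ is the average of $D\Theta_{\tau(x_j)}$ over the segment from $z_j$ to $z_j'$. It is the identity unless $x_j\in V$. If $x_j\in V$ and $|j|<n$, we call $j$ a visit. By~\eqref{entry}, the $(\xi,\xi)$ entry $\alpha_j$ of $M_j$ satisfies
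\begin{equation}\label{alpha}
\alpha_j\ge\max\big(\tfrac12\dist(x_j,q)^2,\ \tfrac1{24}|\Delta_j|^2\big).
\end{equation}
Let $|j|<n$, and let $j-k_-$ and $j+k_+$ be the nearest visits before and after $j$. Solve the recursion forward for the $\zeta$-component of $\Delta_j$, and backward for the $\xi$-component of $M_j\Delta_j$. This gives
\begin{equation}\label{recursion}
\alpha_j|\Delta_j|\le8a^{-3k_-}|\Delta_{j-k_-}|+8a^{-3k_+}|\Delta_{j+k_+}|+C\varepsilon_j,
\end{equation}
where a term is omitted if the corresponding visit does not exist.

Let $j$ be a visit that maximizes $|\Delta_j|\varepsilon_j^{-1/3}$. Then $|\Delta_{j\pm k_\pm}|\le a^{k_\pm/3}|\Delta_j|$. By~\eqref{return} and~\eqref{alpha}, $\alpha_j\ge\frac12c_0^2a^{-2k_\pm}$, and $k_\pm$ are large when $r_0$ is small. We fix $r_0$ so small that each of the first two terms on the right of~\eqref{recursion} is at most $\alpha_j|\Delta_j|/4$. Then $\alpha_j|\Delta_j|\le C\varepsilon_j$, and~\eqref{alpha} gives $|\Delta_j|\le C\varepsilon_j^{1/3}$. By maximality this holds at every visit. If $0$ is not a visit, then $\alpha_0=1$ and~\eqref{recursion} gives the same bound at $j=0$. Thus the two initial points are at distance at most $Ca^{-n/3}$.

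For small $r_1$ the map $f$ is $C^0$-close to $g$. By Walters' theorem~\cite{W} there is a continuous surjection $h$, $10^{-4}$-close to the identity, with $h\circ f=g\circ h$. If $\dist(h(y),h(y'))\le10^{-4}a^{-3n}$, then the $f$-orbits of $y$ and $y'$ are $10^{-3}$-close for $|j|\le n$. Hence $\dist(y,y')\le Ca^{-n/3}$. So $h$ is injective and $h^{-1}$ is H\"older. Finally, $h$ is H\"older by the same argument with the roles of $f$ and $g$ exchanged.
\end{proof}

\end{document}
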